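# A short proof of Galateau's bound for the essential minimum, without ordinary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galateau proved a lower bound, optimal up to logarithms, for the essential minimum of a subvariety $V$ of an abelian variety with a positive density of ordinary primes. We give a short proof that compares the Hilbert functions of $V$ and $[p]V$ for a single prime $p$. It uses no zero estimate and no descent on obstructing subvarieties. It also removes the hypothesis on ordinary primes and lowers the exponent of the logarithm.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g\ge1$ over $\overline{\mathbb Q}\subset\mathbb C$. Let $L$ be an ample symmetric line bundle on $A$, with Néron–Tate height $\hat h$. Degrees are taken with respect to $L$, and subvarieties are closed and irreducible. A *coset* is a translate of an abelian subvariety. For a subvariety $V\subsetneq A$ we write:

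- $\langle V\rangle$ for the smallest coset containing $V$;
- $\omega(V)$ for the least degree of a hypersurface of $A$ containing $V$;
- $\mu(V)$ for the essential minimum, the infimum of the $\theta$ such that $\{x\in V:\hat h(x)\le\theta\}$ is Zariski dense in $V$.

### Known results

Ullmo [U] and Zhang [Z] proved that $\mu(V)>0$ unless $V$ is a torsion coset. For $V$ not a coset, David and Philippon [DP] gave a lower bound that is a large negative power of $\deg V$. The best known dependence on $V$ in arbitrary codimension is the following.

**Theorem (Galateau [G2]).** *Suppose that $A$ has ordinary reduction at a positive density of primes of a number field of definition. If $V\subsetneq A$ has codimension $k$ and $\langle V\rangle=A$, then*
$$
\mu(V)\ge\frac{C(A,L)}{\omega(V)}\,\bigl(\log(3\deg V)\bigr)^{-\lambda(k)},\qquad \lambda(k)=(5g(k+1))^{k+1}, \tag{1}
$$
*where $C(A,L)>0$.*

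The hypothesis on ordinary primes is conjectured always to hold, but this is open. For $k\le2$, the earlier paper [G1] gives an exponent independent of $g$, also under a hypothesis on the reductions of $A$. Checcoli, Veneziano and Viada [CVV] deduce from (1) bounds for the case $\langle V\rangle\neq A$.

The toric analogue of (1) is due to Amoroso and David [AD]. Its simplest proof known to me is that of Amoroso and Viada [AV1]. They replace the descent of [AD] by an induction on the codimension, using the Hilbert function bounds of Chardin and Chardin–Philippon.

### What is new

**Theorem 1.** *For every $(A,L)$ there is $c(A,L)>0$ with the following property. Let $V$ be a subvariety of $A$, and let $Z$ be an effective divisor of degree $\delta$ whose support contains $V$ but not $\langle V\rangle$. Then*
$$
\mu(V)\ge\frac{c(A,L)}{\delta\,(\log3\delta)^{4g^2}}.
$$

**Corollary 2.** *If $V\subsetneq A$ and $\langle V\rangle=A$, then*
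$$
\mu(V)\ge\frac{c(A,L)}{\omega(V)\,(\log 3\omega(V))^{4g^2}}.
$$
*In particular, (1) holds for every abelian variety over $\overline{\mathbb Q}$.*

Here is the idea. Let $H_V$ be the Hilbert function of $V$, and let $D$ be somewhat larger than $\delta$.

- In characteristic zero, $[p]$ is given by forms of degree $p^2$. A trace argument shows that $H_{[p]V}(D)$ is at least about $H_V(p^2D)$ (§4).
- Modulo $p$, the map $[p]$ is given by $p$-th powers of forms of degree $p$, whether or not the reduction is ordinary. If $\mu(V)$ is small, the product formula then bounds $H_{[p]V}(D)$ by $H_V(pD)$ times a power of $\log D$ (§3).
- Since $H_V$ grows at least linearly, these two bounds conflict once $p$ exceeds a power of $\log\delta$ (§5).

The proof in [G2] uses $p$-adic estimates for torsion points, derivations on a stretched embedding, Chardin's theorems, Philippon's zero estimate, and a descent through chains of obstructing varieties. None of these is needed here. Neither is the Chardin–Philippon bound, nor the induction on the codimension of [AV1]. The only induction is a projection to a smaller abelian variety in one degenerate case, and all quoted results are textbook facts.

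### Borrowed ideas

The use of Frobenius congruences in height bounds goes back to Dobrowolski [D]. The inseparability of $[p]$ was exploited by Raynaud [R] for the Manin–Mumford conjecture. Comparing two Hilbert functions through a determinant is Amoroso's idea [A], also used in [AV1] and [G2]. The forms in Lemma 7 are a variant of those of Baker [B] and Looper [L]. The stabiliser argument in §4 is related to one in [AV2]. Approximating all abelian subvarieties by finitely many is a device used by Habegger [H] and Viada [V]. No result of these papers is assumed.

## 2. Preliminaries

We use the following standard facts on abelian varieties [M, BL, HS, EGM].

**(F1)** If $M$ is a symmetric line bundle, then $[m]^*M\cong M^{m^2}$. A torsion line bundle $M$ lies in $\operatorname{Pic}^0$, and so satisfies $[-1]^*M\cong M^{-1}$.

**(F2)** If $M$ is ample, then $M^2$ is globally generated, $M^3$ is very ample, and $(M^g)=g!\,h^0(M)$.

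**(F3)** Over $\mathbb C$, a line bundle defines a Hermitian form on the Lie algebra. The form is positive definite exactly when the bundle is ample, and is positive semidefinite for an effective divisor. For an ample bundle, the orthogonal complement of the Lie algebra of an abelian subvariety is again the Lie algebra of an abelian subvariety.

**(F4)** In characteristic $p$, the relative Frobenius $\mathrm{Fr}$ and the Verschiebung $\mathrm{Ver}$ are isogenies with $\mathrm{Ver}\circ\mathrm{Fr}=[p]$ and $\mathrm{Fr}\circ\mathrm{Ver}=[p]$.

**(F5)** Néron–Tate heights are additive in the line bundle and functorial for homomorphisms. They are nonnegative for ample symmetric bundles.

Replacing $L$ by $L^3$ changes heights and degrees by constant factors. After a generic projection we may therefore assume that
$$
A\subset\mathbb P^n,\qquad n=2g+1,\qquad L=\mathcal O_A(1).
$$
A *form* is a homogeneous polynomial in $X=(X_0,\dots,X_n)$. The Hilbert function $H_V(D)$ is the dimension of the space of forms of degree $D$ modulo those vanishing on $V$. Inclusions involving a divisor refer to its support.

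Choose a number field $K$ and an integer $N_0\ge1$, divisible by $2\operatorname{disc}K$, such that $A$ extends to an abelian scheme $\mathcal A\subset\mathbb P^n$ over $\mathcal O_K[1/N_0]$ on which $\mathcal O(1)$ is symmetric. Serre vanishing and base change, applied to the ideal sheaf of $\mathcal A$, give an integer $D_0$ such that:

**(S)** On $A$ and on every fibre of $\mathcal A$, each section of $\mathcal O(D)$ with $D\ge D_0$ is given by a form of degree $D$.

**Lemma 3.** *Let $Z\ne0$ be an effective divisor on $A$, and let $m\ge\deg Z$ be an integer. Then $L^m(-Z)$ is ample, and the support of $Z$ is the common zero set of a family of sections of $L^{2m}$.*

*Proof.* The eigenvalues of the Hermitian form of $Z$ with respect to that of $L$ are nonnegative, and their sum is $g\deg Z/(L^g)$. Since $(L^g)=g!\,h^0(L)>g$, they are all less than $m$. So $L^m(-Z)$ is ample, and $L^{2m}(-2Z)$ is globally generated. ∎

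**Lemma 4.** *If $\dim V\ge1$, then $H_V$ is nondecreasing and $H_V(mD)\ge\frac m2H_V(D)$ for all integers $m,D\ge1$.*

*Proof.* This is Hopf's classical argument. The homogeneous coordinate ring $R$ of $V$ is a domain. So the kernel of $R_a\otimes R_b\to R_{a+b}$ meets the cone of decomposable tensors only in $0$. That cone has dimension $H_V(a)+H_V(b)-1$, so
$$
H_V(a+b)\ge H_V(a)+H_V(b)-1.
$$
Hence $H_V$ is nondecreasing and $H_V(mD)\ge m(H_V(D)-1)$. Finally, $H_V(D)\ge2$. ∎

## 3. The arithmetic inequality

### Local heights

Absolute values $|\cdot|_w$ on $\overline{\mathbb Q}$ extend the usual ones on $\mathbb Q$, and $\|\cdot\|_w$ denotes the maximum norm.

Fix an integer $m_0\ge2$ with $q=m_0^2\ge D_0$. By (F1) and (S), the map $[m_0]$ is given by a tuple $\phi=(\phi_0,\dots,\phi_n)$ of forms of degree $q$ over $\mathcal O_K$ with no common zero on $A$. By the Nullstellensatz there is an integer $a\ge q$ such that
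$$
\text{every form of degree at least $a$ lies in }(\phi_0,\dots,\phi_n)+I(A). \tag{2}
$$
It follows that, for all coordinate vectors $\mathbf y$ of points of $A$,
$$
\bigl|\log\|\phi(\mathbf y)\|_w-q\log\|\mathbf y\|_w\bigr|\le c_w .
$$
Here $c_w$ equals a constant $c_0$ if $w$ lies above a certain finite set $S$ of places of $\mathbb Q$, and $c_w=0$ otherwise.

Let $\phi^i$ be the $i$-th iterate of $\phi$. By Tate's telescoping argument, the limit $\hat h_w(\mathbf y)=\lim_i q^{-i}\log\|\phi^i(\mathbf y)\|_w$ exists and satisfies
$$
\bigl|\hat h_w(\mathbf y)-\log\|\mathbf y\|_w\bigr|\le c_w,\qquad \hat h_w(\phi(\mathbf y))=q\,\hat h_w(\mathbf y). \tag{3}
$$
If $\mathbf y$ represents $y$ and has coordinates in a number field $K'\supset K$, then $\hat h(y)=\sum_w n_w\hat h_w(\mathbf y)$. The sum is over the places of $K'$, and $n_w=[K'_w:\mathbb Q_w]/[K':\mathbb Q]$.

Call a prime $p$ *good* if $p\nmid N_0$, $p\notin S$ and $p\ge D_0$. All sufficiently large primes are good.

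### The places above $p$

In the next two lemmas, $p$ is a good prime and $w$ is any place of $\overline{\mathbb Q}$ above $p$, with valuation ring $O$. A vector $\mathbf x$ is *primitive* if $\|\mathbf x\|_w=1$.

**Lemma 5.** *There are forms $t_0,\dots,t_n\in O[X]$ of degree $p$ with the following property. If $\mathbf x$ is a primitive vector representing $x\in A$, then $[p]x$ is represented by a primitive vector $\mathbf y$ with*
$$
\mathbf y\equiv\bigl(t_0(\mathbf x)^p,\dots,t_n(\mathbf x)^p\bigr)\pmod{pO}.
$$

*Proof.* Let $\mathfrak p$ be the prime of $K$ below $w$, let $\mathbb F$ be its residue field, and let $\bar A$ be the fibre of $\mathcal A$ over $\mathbb F$. The map $\mathrm{Fr}:\bar A\to\bar A^{(p)}\subset\mathbb P^n_{\mathbb F}$ raises coordinates to the $p$-th power.

The line bundle $M=\mathrm{Ver}^*\mathcal O(1)\otimes\mathcal O(-p)$ on $\bar A^{(p)}$ is symmetric, and $\mathrm{Fr}^*M=[p]^*\mathcal O(1)\otimes\mathcal O(-p^2)$ is trivial. Hence $M^{p^2}\cong[p]^*M=\mathrm{Ver}^*\mathrm{Fr}^*M$ is trivial. Since $M$ is symmetric and torsion, $M^2$ is trivial by (F1). As $p$ is odd, $M$ is trivial.

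Property (S) also holds for $\bar A^{(p)}$, which is a Galois conjugate of $\bar A$. So $\mathrm{Ver}$ is given by forms $u_0,\dots,u_n$ of degree $p$ with no common zero on $\bar A^{(p)}$. Since $\mathbb F$ is perfect, there are forms $t_i\in\mathcal O_K[X]$ of degree $p$ such that $t_i^p$ reduces to $u_i(X_0^p,\dots,X_n^p)$. Thus $[p]=(t_0^p:\dots:t_n^p)$ as a morphism on $\bar A$.

Because $\mathfrak p$ is unramified, $O/pO$ is an $\mathbb F$-algebra. Evaluate this identity of morphisms at the point of $\bar A(O/pO)$ defined by $\mathbf x$. This gives the congruence up to a unit of the local ring $O/pO$. Lift that unit to $O$ and absorb it into $\mathbf y$. ∎

For a subvariety $V$ and integers $D,T\ge1$, put
$$
E=T(D+n),\qquad r=(2nT)^nH_V(pD). \tag{4}
$$

**Lemma 6.** *Let $F_1,\dots,F_N\in O[X]$ be forms of degree $E$, and let $\mathbf y_1,\dots,\mathbf y_N$ be primitive vectors representing points of $[p]V$. Then*
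$$
|\det(F_j(\mathbf y_i))|_w\le p^{-T(N-r)}.
$$

*Proof.* Fix a monomial order. By the *leading monomial* of a form over $O$ we mean that of its reduction modulo the maximal ideal, when this reduction is nonzero. Let $Y$ be the set of primitive vectors representing points of $[p]V$.

*Forms divisible by $p$ on $Y$.* Let $I$ be the space of forms $f$ of degree $D$ over $\overline{\mathbb Q}$ such that $f(t_0,\dots,t_n)$ vanishes on $V$. Its codimension is at most $H_V(pD)$. The module $O[X]_D/(I\cap O[X]_D)$ is finitely generated and torsion-free, hence free. So the reduction of $I\cap O[X]_D$ has the same codimension as $I$. Therefore, outside a set $\mathcal B$ of at most $H_V(pD)$ exponents $\beta$, every monomial $X^\beta$ of degree $D$ is the leading monomial of some $f_\beta\in I\cap O[X]_D$.

Let $f_\beta^*$ be obtained by raising the coefficients of $f_\beta$ to the $p$-th power. It has the same leading monomial. For $x\in V$ and $\mathbf x,\mathbf y$ as in Lemma 5,
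$$
f_\beta^*(\mathbf y)\equiv f_\beta\bigl(t_0(\mathbf x),\dots,t_n(\mathbf x)\bigr)^p=0\pmod{pO}.
$$
So all values of $f_\beta^*$ on $Y$ are divisible by $p$.

*Forms divisible by $p^T$ on $Y$.* Let $X^\alpha$ be a monomial of degree $E$. We have $\sum_i\lfloor\alpha_i/T\rfloor>E/T-(n+1)=D-1$. So we can write $\alpha=T\beta+\gamma$ with $\beta,\gamma\in\mathbb Z_{\ge0}^{n+1}$, $|\beta|=D$ and $|\gamma|=nT$. Fix one such decomposition for each $\alpha$, and put
$$
e_\alpha=\begin{cases}(f_\beta^*)^T\,X^\gamma&\text{if }\beta\notin\mathcal B,\\ X^\alpha&\text{if }\beta\in\mathcal B.\end{cases}
$$
In the first case, the values of $e_\alpha$ on $Y$ are divisible by $p^T$. The second case occurs at most $|\mathcal B|(nT+1)^n\le r$ times.

The leading monomial of $e_\alpha$ is $X^\alpha$, so the $e_\alpha$ form an $O$-basis of $O[X]_E$. Expand the $F_j$ in this basis. The determinant becomes an $O$-linear combination of determinants formed from $N$ distinct $e_\alpha$. Each of these has at least $N-r$ columns divisible by $p^T$. ∎

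### The other places

Ordinary monomials of degree $E$ would give an error $O(E)$ at the places above $S$. The following forms reduce it to $O(\log E)$.

**Lemma 7.** *For $E\ge3$, the forms of degree $E$ are spanned modulo $I(A)$ by forms $F\in\mathcal O_K[X]$ that satisfy*
$$
\log|F(\mathbf y)|_w\le E\,\hat h_w(\mathbf y)+2a\,c_w\log E
$$
*for all places $w$ and all coordinate vectors $\mathbf y$ of points of $A$.*

*Proof.* By repeated use of (2), each form is congruent modulo $I(A)$ to a linear combination of products $M_0\cdot(M\circ\phi)$, where $M_0$ and $M$ are monomials and $\deg M_0<a$. Composition with $\phi$ preserves $I(A)$, so we can treat $M$ in the same way and iterate. The forms of degree $E$ are therefore spanned modulo $I(A)$ by the products
$$
F=\prod_{0\le i\le\log_qE}M_i\circ\phi^i,
$$
where the $M_i$ are monomials with $\deg M_i<a$ and $\sum_i q^i\deg M_i=E$. By (3),
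$$
\log|M_i(\phi^i(\mathbf y))|_w\le\deg M_i\cdot\bigl(q^i\hat h_w(\mathbf y)+c_w\bigr).
$$
Now sum over $i$. There are at most $1+\log_qE\le2\log E$ terms. ∎

**Proposition 8.** *There is $c_1=c_1(A,L)$ with the following property. Let $p$ be a good prime, and let $V,D,T,E,r$ be as in (4). If $H_{[p]V}(E)\ge2r$, then*
$$
p^2E\,\mu(V)\ge\tfrac12T\log p-c_1\log E.
$$

*Proof.* Let $\theta>\mu(V)$ and $N=H_{[p]V}(E)$, so that $N\le(E+1)^n$. Choose forms $F_1,\dots,F_N$ as in Lemma 7 that are linearly independent on $[p]V$. The points of height at most $p^2\theta$ are dense in $[p]V$. So we can choose $N$ of them, with coordinate vectors $\mathbf y_i$ over a number field $K'\supset K$, such that $\Delta=\det(F_j(\mathbf y_i))\neq0$.

For each place $w$ of $K'$, put
$$
\Lambda_w=\frac1N\Bigl(\log|\Delta|_w-E\sum_i\hat h_w(\mathbf y_i)\Bigr).
$$
This is unchanged when the $\mathbf y_i$ are rescaled. The product formula gives
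$$
\sum_wn_w\Lambda_w\ge-p^2E\theta .
$$

If $w\mid p$, rescale the $\mathbf y_i$ to be primitive. Then $\hat h_w(\mathbf y_i)=0$ by (3). Since $N\ge 2r$, Lemma 6 gives $\Lambda_w\le-\frac12T\log p$.

At the other finite places, Lemma 7 gives $\Lambda_w\le2a\,c_w\log E$. At the archimedean places it gives the same bound plus $\frac1N\log N!\le n\log(E+1)$.

The weights $n_w$ above each place of $\mathbb Q$ sum to $1$. Therefore
$$
p^2E\theta\ge\tfrac12T\log p-2a\,c_0|S|\log E-n\log(E+1).
$$
Let $\theta$ tend to $\mu(V)$. ∎

## 4. The geometric inequality

**Proposition 9.** *Let $V$ be a subvariety contained in an effective divisor $Z$ of degree $\delta$. Suppose that no nonzero abelian subvariety $B$ satisfies $V+B\subset Z$. Then there is a positive integer $\nu\le(2\delta)^g\deg A$ such that*
$$
H_{[p]V}(E)\ge H_V\bigl(p^2E-2p^{2g}\delta\bigr)
$$
*for all primes $p\nmid\nu$ and all integers $E\ge\max(D_0,\,2p^{2g-2}\delta)$.*

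*Proof.* The set $\Sigma=\{s\in A:V+s\subset Z\}$ is closed and contains $0$. Put
$$
G=\{t\in A:\Sigma+t\subset\Sigma\}=\bigcap_{v\in V,\ s\in\Sigma}(Z-v-s).
$$
By noetherianity, $\Sigma+t\subset\Sigma$ implies $\Sigma+t=\Sigma$. So $G$ is a closed subgroup. Since $G\subset\Sigma$, we have $V+G\subset Z$, and the hypothesis forces $G$ to be finite. Put $\nu=|G|$.

By Lemma 3, $G$ is the common zero set of a family of sections of $L^{2\delta}$. Hence $g$ general linear combinations of these sections have finitely many common zeros. Bézout's theorem gives $\nu\le(2\delta)^g\deg A$.

Let $p\nmid\nu$ and $t\in A[p]\setminus\{0\}$. Then $t\notin G$, so there is $s\in\Sigma$ with $s+t\notin\Sigma$. The divisor $Z_t=Z-s-t$ contains $V-t$ but not $V$. The sum of the divisors $Z_t$ has degree less than $p^{2g}\delta$, and it does not contain $V$ because $V$ is irreducible. Put $e=2p^{2g}\delta$. By Lemma 3, there is a section $Q$ of $L^e$ that vanishes on $V-t$ for every $t\in A[p]\setminus\{0\}$, but not on $V$.

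Identify $L^{p^2E}$ with $[p]^*L^E$. The finite étale map $[p]$ has a trace
$$
\operatorname{Tr}:H^0(A,L^{p^2E})\to H^0(A,L^E),\qquad(\operatorname{Tr}u)(y)=\sum_{[p]x=y}u(x).
$$
Let $f$ be a form of degree $p^2E-e$, and let $x\in V$. By the choice of $Q$,
$$
\operatorname{Tr}(Qf)([p]x)=(Qf)(x).
$$
So $\operatorname{Tr}(Qf)$ vanishes on $[p]V$ if and only if $f$ vanishes on $V$. By (S), $\operatorname{Tr}(Qf)$ is given by a form of degree $E$. Since $f\mapsto\operatorname{Tr}(Qf)$ is linear, the inequality follows. ∎

When the hypothesis of Proposition 9 fails, we project along $B$. The next lemma does this uniformly in $B$.

**Lemma 10.** *There is a finite set $\mathcal C$ of proper abelian subvarieties of $A$ with the following property. For every nonzero abelian subvariety $B$, there is $A'\in\mathcal C$ such that the addition map $\sigma:B\times A'\to A$ is an isogeny and*
$$
\hat h(x)\le5\,\hat h(b+x)\qquad\text{for all }b\in B,\ x\in A'.
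$$

*Proof.* Give $\operatorname{Lie}A_{\mathbb C}$ the Hermitian norm of $L$, and let $\pi_B$ be the orthogonal projector with kernel $\operatorname{Lie}B$. These projectors form a bounded subset of a finite-dimensional space. So there are finitely many nonzero abelian subvarieties $B_i$ such that every nonzero $B$ satisfies, for some $i$, both $\dim B=\dim B_i$ and $\|\pi_B-\pi_{B_i}\|\le\frac12$ in operator norm. Let $\mathcal C$ consist of the orthogonal complements of the $B_i$, given by (F3).

Given $B$, choose such an $i$ and let $A'$ be the complement of $B_i$. For $u\in\operatorname{Lie}B$ and $v\in\operatorname{Lie}A'$,
$$
\|u+v\|\ge\|\pi_Bv\|\ge\|\pi_{B_i}v\|-\tfrac12\|v\|=\tfrac12\|v\|.
$$
So the differential of $\sigma$ is injective, and $\sigma$ is an isogeny by the dimension count. Moreover, the Hermitian form $5\|u+v\|^2-\|v\|^2$ is positive definite. Thus the symmetric bundle $\sigma^*L^5\otimes\mathrm{pr}_2^*L^{-1}$ is ample, and (F5) gives the inequality. ∎

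## 5. Proofs of the main results

### Proof of Theorem 1

Since $V\ne\langle V\rangle$, we have $1\le\dim V<g$. We use induction on $g$, the case $g=1$ being vacuous.

**Case 1: no nonzero abelian subvariety $B$ satisfies $V+B\subset Z$.**

Let $C$ be sufficiently large in terms of $(A,L)$, and put
$$
T=\lceil C\log3\delta\rceil,\qquad P=8(2n)^nT^{2g}.
$$
Let $\nu$ be given by Proposition 9. By the prime number theorem,
$$
\sum_{P<p\le2P}\log p\ge P/2\ge T>\log\nu.
$$
So there is a prime $p\in(P,2P]$ not dividing $\nu$. It is good because $p>C$. Put
$$
D=p^{2g-2}\delta,\qquad E=T(D+n).
$$
Then $p^2E-2p^{2g}\delta\ge(T-2)p\cdot pD$, and $T\ge\max(4,D_0)$. Proposition 9 and Lemma 4 give
$$
H_{[p]V}(E)\ge\frac{(T-2)p}{2}H_V(pD)\ge\frac{TP}{4}H_V(pD)=2(2nT)^nH_V(pD),
$$
where the equality uses $n=2g+1$. So Proposition 8 applies.

We have $E\le(n+1)TD\le p^{2g-1}\delta$, so $\log E\le2g\,(\log p)(\log3\delta)$. If $C\ge8gc_1$, this gives $c_1\log E\le\frac14T\log p$. By Proposition 8,
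$$
\mu(V)\ge\frac{T\log p}{4p^2E}\ge\frac1{4(n+1)\,p^{2g}\,\delta}.
$$
Finally, $p^{2g}\le(2P)^{2g}$ is at most a constant times $(\log3\delta)^{4g^2}$. This proves the theorem in Case 1.

**Case 2: $V+B\subset Z$ for some nonzero abelian subvariety $B$.**

Take $A'$ and $\sigma$ from Lemma 10. Let $W$ be a component of $\sigma^{-1}(V)$ that maps onto $V$, and put $V'=\mathrm{pr}_2(W)\subset A'$. Then $V'+B=V+B$. A dense subset of $V$ has dense preimage in $W$, and this projects to a dense subset of $V'$. So Lemma 10 gives
$$
\mu(V')\le5\mu(V).
$$

The coset $\langle V'\rangle+B$ contains $V$, hence $\langle V\rangle$, so it is not contained in $Z$. Choose $b\in B$ with $\langle V'\rangle\not\subset Z-b$. Then $Z'=(Z-b)|_{A'}$ is an effective divisor on $A'$ that contains $V'$ but not $\langle V'\rangle$. Since $L^\delta(-Z)$ is ample by Lemma 3, we have $\deg Z'\le\delta\deg A'$.

Apply the induction hypothesis to $V'$ and $Z'$ in $(A',L|_{A'})$. As $A'$ belongs to the finite set $\mathcal C$, the resulting constant depends only on $(A,L)$. ∎

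### Proof of Corollary 2

For the first bound, apply Theorem 1 to a hypersurface $Z\supset V$ of degree $\omega(V)$.

To deduce (1), we may again take $L$ very ample. Then $V$ is an intersection of hypersurfaces of $\mathbb P^n$ of degree at most $\deg V$, namely cones over $V$. One of them does not contain $A$, so $\omega(V)\le\deg A\cdot\deg V$. Hence $\log3\omega(V)$ is at most a constant times $\log(3\deg V)$. Since $\log(3\deg V)>1$ and $\lambda(k)\ge\lambda(1)=100g^2>4g^2$, inequality (1) follows. ∎

## References

The statements of [G1] and [G2] are quoted from their arXiv versions.

[A] F. Amoroso, *Bogomolov on tori revisited*, preprint, 2007.

[AD] F. Amoroso, S. David, *Minoration de la hauteur normalisée dans un tore*, J. Inst. Math. Jussieu 2 (2003), 335–381.

[AV1] F. Amoroso, E. Viada, *Small points on subvarieties of a torus*, Duke Math. J. 150 (2009), 407–442.

[AV2] F. Amoroso, E. Viada, *Small points on rational subvarieties of tori*, Comment. Math. Helv. 87 (2012), 355–383.

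[B] M. Baker, *A lower bound for average values of dynamical Green's functions*, Math. Res. Lett. 13 (2006), 245–257.

[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[CVV] S. Checcoli, F. Veneziano, E. Viada, *A sharp Bogomolov-type bound*, New York J. Math. 18 (2012), 891–910.

[D] E. Dobrowolski, *On a question of Lehmer and the number of irreducible factors of a polynomial*, Acta Arith. 34 (1979), 391–401.

[DP] S. David, P. Philippon, *Minorations des hauteurs normalisées des sous-variétés de variétés abéliennes II*, Comment. Math. Helv. 77 (2002), 639–700.

[EGM] B. Edixhoven, G. van der Geer, B. Moonen, *Abelian Varieties*, book manuscript, Chapter 5.

[G1] A. Galateau, *Le problème de Bogomolov effectif sur les variétés abéliennes*, Algebra Number Theory 4 (2010), 547–598; arXiv:0805.2663.

[G2] A. Galateau, *Une minoration du minimum essentiel sur les variétés abéliennes*, Comment. Math. Helv. 85 (2010), 775–812; arXiv:0807.0171.

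[H] P. Habegger, *Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension*, Invent. Math. 176 (2009), 405–447.

[HS] M. Hindry, J. Silverman, *Diophantine Geometry: An Introduction*, Springer, 2000.

[L] N. Looper, *Arakelov–Green's functions for dynamical systems on projective varieties*, arXiv:2404.06981.

[M] D. Mumford, *Abelian Varieties*, 2nd ed., Oxford University Press, 1974.

[R] M. Raynaud, *Courbes sur une variété abélienne et points de torsion*, Invent. Math. 71 (1983), 207–233.

[U] E. Ullmo, *Positivité et discrétion des points algébriques des courbes*, Ann. of Math. 147 (1998), 167–179.

[V] E. Viada, *Lower bounds for the normalized height and non-dense subsets of varieties in an abelian variety*, arXiv:0806.0487.

[Z] S. Zhang, *Equidistribution of small points on abelian varieties*, Ann. of Math. 147 (1998), 159–165.
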